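\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usep``````latex
\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{color}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\defn}[1]{{\color{blue}\it #1}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\gr}{\op{gr}}
\newcommand{\tr}{\op{tr}}
\newcommand{\Sym}{\op{Sym}}
\newcommand{\el}{\op{el}}
\newcommand{\rk}{\op{rank}}

\begin{document}

\title[The rank of depth-three identities]{Bounding the rank of depth-three identities via the Laplacian of a point configuration}
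\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the rank conjecture of Dvir and Shpilka in characteristic zero: the linear forms that occur in a simple, minimal identity $T_1+\cdots+T_k=0$ among products of linear forms span a space of dimension $O(k)$. The dimension is always less than $7(k-2)$, and over the real numbers its exact maximum is $4(k-2)$. Our proof combines two recursions on flats. The first extracts a small subidentity. The second is driven by a Laplacian modeled on the $W$-Laplacian of a reflection group, and gives a linear Sylvester--Gallai bound for elementary flats over $\CC$.
\end{abstract}

\maketitle

\section{Introduction}

Products of linear forms are easy to multiply and hard to add. When a few of them do sum to zero, one expects their factors to be in very special position. The standard example is
\begin{equation}\label{Eq: D4}
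(x^2-y^2)(z^2-w^2)+(x^2-z^2)(w^2-y^2)+(x^2-w^2)(y^2-z^2)=0,
\end{equation}
whose twelve factors are the positive roots of type $D_4$. In the theory of hyperplane arrangements, such three-term relations are studied as pencils with three completely reducible fibers \cite{PY}. In complexity theory, a relation with $k$ terms is called a \emph{depth-three identity} of fan-in $k$.

Consider then an identity $T_1+\cdots+T_k=0$, where each $T_i$ is a product of $d$ linear forms. We assume that it is \emph{simple} (the terms have no common factor) and \emph{minimal} (no proper subsum vanishes). Its \emph{rank} is the dimension of the span of all the factors, that is, the number of variables it really involves. Dvir and Shpilka \cite{DS} discovered that the rank is at most $2^{O(k^2)}(\log d)^{k-2}$, and they conjectured that it is in fact $O(k)$, whatever the degree. Bounds of this kind became the basis of algorithms for testing and reconstructing depth-three circuits \cite{KSh}.

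Kayal and Saxena \cite{KSx} showed that the conjecture fails in positive characteristic. Over $\RR$, the first bound independent of $d$ was the $k^{O(k)}$ of Kayal and Saraf \cite{KSf}. Saxena and Seshadhri \cite{SS2} lowered it to $3k^2$, and they obtained $O(k^2\log d)$ over an arbitrary field. Over $\CC$, their method has to be combined with the Sylvester--Gallai theorems of \cite{BDWY,DSW,GK}, and the resulting degree-free bound is exponential in $k$. These are the best earlier results that we know. The main contribution of this paper is a proof of the conjecture over every field of characteristic zero.

\begin{theorem}[The rank conjecture]\label{Thm: main}
Consider a simple, minimal identity $T_1+\cdots+T_k=0$, with $k\geq 3$, among products of linear forms over a field $\FF$.
\begin{enumerate}
\item[i)] If $\FF$ has characteristic zero, its rank is less than $7(k-2)$.
\item[ii)] If $\FF=\RR$, its rank is at most $4(k-2)$, and this value is attained for every $k$.
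\end{enumerate}
\end{theorem}

\subsection*{A recursion on flats driven by the Laplacian}

A finite set $S$ of points in a projective space has an \emph{elementary flat} of rank $m$ if some $m$ independent points of $S$ span no further point of $S$. For $m=2$, this is an ordinary line. We write $\el(S)$ for the largest such $m$. Our first step (Prop.~\ref{Prop: nucleus}) attaches to an identity, over any field, a configuration $S$ for which
\begin{equation}\label{Eq: reduction}
\rk(T_1+\cdots+T_k)\leq 2(k-2)+\rk(S)\qquad\text{and}\qquad \el(S)\leq k-2.
\end{equation}
For real configurations it is classical that $\rk(S)\leq 2\el(S)$. For complex ones, the best bound we know is that of Geelen and Kroeker \cite{GK}: rank $4^{m-1}$ forces an elementary flat of rank $m$. Our second step replaces $4^{m-1}$ by $5(m-1)$.

\begin{theorem}[Elementary flats over $\CC$]\label{Thm: elementary}
Every nonempty finite set $S$ of points in a complex projective space satisfies $\rk(S)<5\el(S)$.
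\end{theorem}

The idea for this comes from the work of Chapuy and Douvropoulos \cite{CD} on chains in the noncrossing partition lattice. Their $W$-Laplacian is a sum of rank one operators, one for each reflection of $W$, and it is a scalar when $W$ is irreducible. When its invariants are expanded and the terms are grouped by flats, this single fact becomes a relation between $W$ and its parabolic subgroups, which is strong enough to solve a recursion.

We do the same without a group. Any configuration splits into layers, and on each layer the Laplacian is as close to a scalar as we like, for a suitable inner product. These scalars play the role of the Coxeter numbers. Grouping by flats of rank two then shows that we can always project from some point while creating few coincidences (Lemma~\ref{Lem: key}). The scalars can only increase under such a projection, so the estimate survives a recursion with linearly many steps.

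All proofs are given in full, apart from the classical real bound just quoted and one estimate that is used only in positive characteristic. Sec.~\ref{Sec: prelim} collects definitions and two algebraic lemmas. Theorem~\ref{Thm: elementary} is proven in Sec.~\ref{Sec: Laplacian} and Theorem~\ref{Thm: main} in Sec.~\ref{Sec: proof}. In Sec.~\ref{Sec: constants} we discuss the optimal constants over $\CC$, which we have not determined.

\section{Identities, elementary flats, and degenerations}
\label{Sec: prelim}

\subsection{Simple and minimal identities}

Let $V$ be a finite-dimensional vector space over $\FF$. We think of its elements as linear forms, so that $\Sym(V)$ is the ring of polynomials on $V^*$.

\begin{definition}
A relation $P_1+\cdots+P_k=0$ among nonzero polynomials is \defn{minimal} if $\sum_{i\in I}P_i\neq0$ for every nonempty proper subset $I\subset\{1,\ldots,k\}$. It is \defn{simple} if the $P_i$ have no nonconstant common factor. If each $P_i$ is a scalar times a product of linear forms, the dimension of the span of all these forms is the \defn{rank} of the relation.
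\end{definition}

The terms of a minimal relation among products of linear forms all have the same degree $d$. None of the three notions changes when the field is extended. Identities among products of \emph{affine} forms are covered as well, since homogenization preserves simplicity and minimality and does not lower the rank.

\begin{example}\label{Ex: gluing}
The identity \eqref{Eq: D4} is simple and minimal, with $k=3$ and rank $4$. Suppose that $T_1+\cdots+T_k=0$ is simple and minimal, and let $A+B+C=0$ be a copy of \eqref{Eq: D4} in four new variables. Then
\[
T_1C+\cdots+T_{k-1}C-T_kA-T_kB=0
\]
is a simple identity with $k+1$ terms. It is also minimal. Indeed, a vanishing subsum cannot contain exactly one of the last two terms, because $C$ is proportional to neither $A$ nor $B$. Any other vanishing subsum comes from one of the original identity. The rank has grown by $4$, so we obtain real identities of rank $4(k-2)$ for all $k\geq3$.
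\end{example}

\subsection{Elementary flats}

Let $S$ be a finite set of points in the projective space of a vector space. Its \defn{rank} is the dimension of its linear span, and a \defn{flat} is a subspace spanned by points of $S$. A flat is \defn{elementary} if the number of points of $S$ that it contains equals its dimension, which we also call its rank. Subflats of an elementary flat are elementary. As in the introduction, $\el(S)$ is the largest rank of an elementary flat.

The following generalization of the Sylvester--Gallai theorem is due to Hansen and to Bonnice and Edelstein; see also \cite{SS2} for this formulation.

\begin{theorem}[{\cite{Han,BE}}]\label{Thm: Hansen}
Every finite set $S$ of points in a real projective space satisfies $\rk(S)\leq2\el(S)$.
\end{theorem}

\subsection{Degeneration along a flag}

Consider a flag of subspaces $0=U_0\subset U_1\subset\cdots\subset U_s\subseteq V$ and put $U_{s+1}=V$. For a linear form $\ell\in U_j\setminus U_{j-1}$, let $\gr\ell$ be its image in $U_j/U_{j-1}$. Extending this multiplicatively, each nonzero product of linear forms $T$ degenerates to a nonzero polynomial
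\[
\gr T\in\Sym(U_1/U_0)\otimes\cdots\otimes\Sym(U_s/U_{s-1})\otimes\Sym(V/U_s).
\]
We call its last tensor factor, which is defined up to a scalar, the \defn{tail} of $T$.

\begin{definition}
Fix a minimal identity $T_1+\cdots+T_k=0$ among products of linear forms. A flag is \defn{admissible} if $\sum_{i\in I}\gr T_i\neq0$ for every nonempty proper subset $I$.
\end{definition}

\begin{lemma}\label{Lem: flags}
For an admissible flag, $\gr T_1+\cdots+\gr T_k=0$ is a minimal relation. Moreover, an admissible flag remains admissible when some of its subspaces are omitted.
\end{lemma}

\begin{proof}
Inserting one more subspace in a flag replaces each $\gr T_i$ by its part of lowest degree in the variables of that subspace. If a nonempty family of nonzero polynomials has sum zero, then the lowest parts of those members that have the smallest order also sum to zero. Hence a nonempty vanishing subsum for one flag contains a nonempty vanishing subsum for each of its refinements. This gives the second claim. For the first, apply the same observation to the trivial flag and the full sum.
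\end{proof}

\subsection{Relations in separated variables}

Degeneration produces relations whose terms are products of polynomials in disjoint sets of variables. The next lemma limits their size. It is a special case of the splitting theorem of Lovitz and Petrov \cite{LP}. For completeness we prove it by the Dyson transform, as in the linear versions of Kneser's theorem \cite{HLX,MZ}.

\begin{lemma}\label{Lem: Kneser}
Let $\FF$ be infinite, and let $\sum_{i=1}^kP_{i,1}P_{i,2}\cdots P_{i,s}=0$ be a minimal relation in which the polynomials $P_{i,j}$ with different $j$ involve disjoint sets of variables. If $d_j$ is the dimension of the span of $P_{1,j},\ldots,P_{k,j}$, then
\[
\sum_{j=1}^s(d_j-1)\leq k-2.
\]
\end{lemma}

\begin{proof}
Choose a point $w$ at which no nonempty proper subsum vanishes, and let $c_i$ be the value of the $i$-th term at $w$. We view $\FF^k$ as an algebra under the coordinatewise product. The hyperplane $C=\{z\in\FF^k:\sum c_iz_i=0\}$ contains no idempotent other than $0$ and $1$.

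Let $A_j\subseteq\FF^k$ be the span of the vectors $\big(P_{i,j}(x)/P_{i,j}(w)\big)_{i=1}^k$, as $x$ varies. It has dimension $d_j$ and contains $1$. Since the variables are separated, the span of products $A_1\cdots A_s$ lies in $C$. As $\dim C=k-1$, it is enough to prove that
\[
\dim(AB)\geq\dim A+\dim B-1
\]
for all subspaces $A,B$ that contain $1$ and satisfy $AB\subseteq C$.

Consider the pairs $(A',B')$ of subspaces containing $1$ such that $A'B'\subseteq AB$ and $\dim A'+\dim B'=\dim A+\dim B$. Choose one with $\dim B'$ minimal. For every invertible $e\in A'$, the pair $(A'+eB',\,B'\cap e^{-1}A')$ has the same properties, and therefore $eB'\subseteq A'$. The invertible elements span $A'$, so $A'B'\subseteq A'$. Thus $A'$ contains every polynomial in any element $b\in B'$. If $b$ were not a scalar, one of these polynomials would be a nontrivial idempotent in $A'\subseteq C$. Hence $\dim B'=1$, and $\dim(AB)\geq\dim A'=\dim A+\dim B-1$.
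\end{proof}

\section{The Laplacian of a configuration and a recursion on its flats}
\label{Sec: Laplacian}

In this section $V$ is a complex vector space of dimension $r$, and $E$ is a finite family of nonzero vectors that spans $V$. We allow parallel members, since projections will create them. For a subspace $U$, we write $n(U)$ for the number of members of $E$ in $U$.

\begin{definition}[The Laplacian]
Given a Hermitian inner product on $V$, let $P_e$ be the orthogonal projection on the line spanned by $e$. The \defn{Laplacian} of $E$ is the operator
\[
L_E:=\sum_{e\in E}P_e.
\]
\end{definition}

If $E$ is the set of positive roots of an irreducible real reflection group, then $2L_E$ is the $W$-Laplacian of \cite{CD}. By Schur's lemma it is a scalar, namely the Coxeter number $h$. For a general family, the Cauchy--Binet formula can stand in for Schur's lemma. This is the radial isotropic position of Barthe and Forster \cite{Bar,For}; we prove the approximate form that we need.

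\begin{proposition}\label{Prop: scalar}
Put $\delta=|E|/r$, and assume that $n(U)\leq\delta\dim U$ for every subspace $U$. Then for each $\varepsilon>0$ there is an inner product on $V$ for which all eigenvalues of $L_E$ are at most $\delta+\varepsilon$.
\end{proposition}

\begin{proof}
Write the members of $E$ as column vectors $v_1,\ldots,v_N$. For $t\in\RR^N$ set
\[
M(t)=\sum_{i=1}^N\exp(t_i)\,v_iv_i^*\qquad\text{and}\qquad\Phi(t)=\log\det M(t)-\frac1\delta\sum_{i=1}^Nt_i.
\]
By the Cauchy--Binet formula, $\det M(t)=\sum_B|\det B|^2\exp\big(\sum_{i\in B}t_i\big)$, where $B$ runs over the bases contained in $E$.

We claim that $\Phi$ is bounded below. Given $t$, renumber so that $t_1\geq\cdots\geq t_N$, and let $i_1<\cdots<i_r$ be the lexicographically first basis. The first $i_j-1$ vectors lie in a subspace of dimension $j-1$, so $i_j-1\leq(j-1)\delta$. It follows that $\delta\, t_{i_j}\geq\int_{(j-1)\delta}^{j\delta}t_{\lceil u\rceil}\,du$. Summing over $j$ gives $\sum_jt_{i_j}\geq\frac1\delta\sum_it_i$, and the claim follows.

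A smooth function on $\RR^N$ that is bounded below has points where its gradient is arbitrarily small. At such a point, take the inner product $\langle u,v\rangle=v^*M^{-1}u$. Then
\[
\sum_i\exp(t_i)\langle v_i,v_i\rangle\,P_{v_i}=\mathbf I\qquad\text{and}\qquad\exp(t_i)\langle v_i,v_i\rangle=\frac1\delta+\frac{\partial\Phi}{\partial t_i}.
\]
So $L_E$ is as close to $\delta\,\mathbf I$ as we wish.
\end{proof}

\subsection{Layers and densities}

A reducible reflection group has several Coxeter numbers. Their analogs for $E$ come from its Harder--Narasimhan filtration, known in matroid theory as the principal partition \cite{Fuj}. We recall what we need. The basic fact is the inequality
\begin{equation}\label{Eq: supermodular}
n(U+U')+n(U\cap U')\geq n(U)+n(U').
\end{equation}
Put $V_0=0$. Given $V_{j-1}\neq V$, let $\delta_j$ be the maximum of
\[
\frac{n(U)-n(V_{j-1})}{\dim U-\dim V_{j-1}}\qquad\text{over all }U\supsetneq V_{j-1}.
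\]
By \eqref{Eq: supermodular} there is a largest subspace where the maximum is attained, and we call it $V_j$. This produces a flag $0=V_0\subset\cdots\subset V_s=V$ with $\delta_1>\cdots>\delta_s\geq1$. The members of $E$ in $V_j\setminus V_{j-1}$ form the $j$-th \defn{layer}. Their images in $V_j/V_{j-1}$ satisfy the hypothesis of Prop.~\ref{Prop: scalar}, with $\delta=\delta_j$.

We give each member $e$ of the $j$-th layer the \defn{weight} $x_e:=1/\delta_j$, and we write $x(A)=\sum_{e\in A}x_e$ for $A\subseteq E$. By construction,
\begin{equation}\label{Eq: total weight}
x(E)=r.
\end{equation}

A member $b\in E$ is \defn{isolated} if no other member is parallel to it. In that case we write $E/b$ for the family of images of the other members in $V/\langle b\rangle$. These images are nonzero and they span the quotient.

\begin{lemma}\label{Lem: monotone}
If $b$ is isolated, the weight of any other member in $E/b$ is at most its weight in $E$.
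\end{lemma}

\begin{proof}
For $\lambda>0$ consider the function $g(U)=n(U)-\lambda\dim U$. If $u_j$ denotes the dimension of the image of $U\cap V_j$ in $V_j/V_{j-1}$, then $g(U)\leq\sum_j(\delta_j-\lambda)u_j$. Hence the largest maximizer $V(\lambda)$ of $g$ is the last $V_j$ with $\delta_j\geq\lambda$, or $0$ if there is none. In other words, $x_e\leq1/\lambda$ if and only if $e\in V(\lambda)$.

The corresponding subspace for $E/b$ is $U'/\langle b\rangle$, where $U'$ is the largest maximizer of $g$ among the subspaces that contain $b$. By \eqref{Eq: supermodular},
\[
g\big(U'+V(\lambda)\big)\geq g(U')+g\big(V(\lambda)\big)-g\big(U'\cap V(\lambda)\big)\geq g(U').
\]
Therefore $V(\lambda)\subseteq U'$ for every $\lambda$, which is the claim.
\end{proof}

\subsection{Grouping by flats of rank two}

The following lemma is the heart of this section. It bounds the weight of the members that stop being isolated when we pass from $E$ to $E/b$.

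\begin{lemma}\label{Lem: key}
Let $A\subseteq E$ be a nonempty set of isolated members. For $b\in A$, let $K(b)$ be the set of those $e\in A\setminus\{b\}$ for which the plane $\langle b,e\rangle$ contains a third member of $E$. Then for some $b\in A$ we have
\[
x\big(K(b)\big)\leq4(1-x_b).
\]
\end{lemma}

\begin{proof}
Fix $\varepsilon>0$ and apply Prop.~\ref{Prop: scalar} to each layer, in its quotient $V_j/V_{j-1}$. For members $e,f$ of the same layer, put $\omega(e,f)=\tr(P_eP_f)\geq0$, computed in that quotient. For members of different layers, put $\omega(e,f)=0$. If $b$ lies in the $j$-th layer, the trace of $P_b$ against the Laplacian of this layer is at most $\delta_j+\varepsilon$. Thus
\begin{equation}\label{Eq: global}
\sum_{f\neq b}x_f\,\omega(b,f)\leq1-x_b+\varepsilon.
\end{equation}

For $b\in A$, each member $f\neq b$ lies in exactly one plane through $b$, so we can group the terms of \eqref{Eq: global} by planes. We claim that each plane $\Pi$ containing at least three members of $E$ satisfies
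\begin{equation}\label{Eq: local}
\sum_{\substack{b,e\in A\cap\Pi\\ b\neq e}}x_bx_e\ \leq\ 4\sum_{b\in A\cap\Pi}\ \sum_{\substack{f\in E\cap\Pi\\ f\neq b}}x_bx_f\,\omega(b,f),
\end{equation}
where the sums are over ordered pairs. Summing \eqref{Eq: local} over these planes and using \eqref{Eq: global} gives
\[
\sum_{b\in A}x_b\cdot x\big(K(b)\big)\leq4\sum_{b\in A}x_b(1-x_b+\varepsilon).
\]
The lemma follows by letting $\varepsilon\to0$.

To prove \eqref{Eq: local}, we may assume that $a:=|A\cap\Pi|\geq2$. Let $j$ be minimal with $\Pi\subseteq V_j$, and put $\xi=1/\delta_j$. Every member in $\Pi$ has weight at most $\xi$, so the left side is at most $a(a-1)\xi^2$. There are two cases.

\emph{Suppose that $\Pi\cap V_{j-1}=0$.} All members in $\Pi$ then belong to the $j$-th layer, and $\Pi$ embeds in $V_j/V_{j-1}$. The Laplacian of any $q$ of these members has trace $q$ and rank at most two, so the trace of its square is at least $q^2/2$. For $q\geq3$, the sum of $\omega$ over their ordered pairs is therefore at least
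\[
\frac{q^2}{2}-q\geq\frac{q(q-1)}{4}.
\]
If $a\geq3$, we apply this to $A\cap\Pi$ and obtain \eqref{Eq: local}. If $A\cap\Pi=\{b,e\}$, we apply it to $b$, $e$ and a third member $f$. This gives $\omega(b,e)+\omega(b,f)+\omega(e,f)\geq3/4$, so the right side of \eqref{Eq: local} is at least $3\xi^2$, while the left side is $2\xi^2$.

\emph{Suppose that $\Pi\cap V_{j-1}$ is a line $\ell$.} The members in $\Pi\setminus\ell$ belong to the $j$-th layer and become parallel in $V_j/V_{j-1}$, so $\omega=1$ on all their pairs. If $\ell$ contains no member of $A$, the right side of \eqref{Eq: local} is at least $4a(a-1)\xi^2$. Otherwise $\ell$ contains just one member of $E$, because the members of $A$ are isolated. Then $\Pi\setminus\ell$ contains at least two members of $E$, and exactly $a-1$ members of $A$. The right side is now at least $4(a-1)\max(a-2,1)\,\xi^2$, which is at least $a(a-1)\xi^2$.
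\end{proof}

\begin{example}
Let $E=A$ be the positive roots of an irreducible, simply laced root system with Coxeter number $h$. There is a single layer, and all weights equal $2/h$. The set $K(b)$ consists of the other positive roots that are not orthogonal to $b$, and it is classical that there are $2h-4$ of them. Since
\[
(2h-4)\cdot\frac2h=4\Big(1-\frac2h\Big),
\]
Lemma~\ref{Lem: key} is an equality here. One may read it as the statement that no complex configuration does worse than a root system.
\end{example}

\subsection{The recursion}

\begin{proof}[Proof of Theorem~\ref{Thm: elementary}]
Let $E_0$ consist of one vector for each point of $S$, and let $r=\rk(S)$. All members of $E_0$ are isolated. Suppose that $E_j$ has been constructed. Let $A_j$ be the set of its isolated members and $D_j$ the set of the others. If $A_j$ is nonempty, choose $b_{j+1}\in A_j$ by Lemma~\ref{Lem: key}, applied with $A=A_j$, and put $E_{j+1}=E_j/b_{j+1}$. The process stops at some step $m\geq1$, where $A_m$ is empty.

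Because $b_{j+1}$ is isolated in $E_j$, the flat $\langle b_1,\ldots,b_{j+1}\rangle$ contains exactly one more point of $S$ than $\langle b_1,\ldots,b_j\rangle$. So $\langle b_1,\ldots,b_m\rangle$ is elementary, and $m\leq\el(S)$.

A member of $A_j\setminus\{b_{j+1}\}$ stays isolated in $E_{j+1}$ unless it lies in $K(b_{j+1})$. Hence $D_{j+1}\subseteq D_j\cup K(b_{j+1})$. Writing $x^{(j)}$ for the weights in $E_j$, Lemmas~\ref{Lem: monotone} and~\ref{Lem: key} give
\[
x^{(j+1)}(D_{j+1})\leq x^{(j)}(D_j)+x^{(j)}\big(K(b_{j+1})\big)<x^{(j)}(D_j)+4.
\]
Now $D_0$ is empty, while $D_m=E_m$ has weight $r-m$ by \eqref{Eq: total weight}. Therefore $r-m<4m$.
\end{proof}

\begin{remark}
Rescaling arguments entered Sylvester--Gallai theory with the rank bounds for design matrices of \cite{BDWY,DSW}. For a single layer, the comparison of $\tr(L_E^2)$ with the contributions of the flats of rank two is the second coefficient of the parabolic recursion in \cite{CD}. De Borbon and Panov \cite{dBP} use such a comparison, for a balanced metric, to prove a Miyaoka--Yau inequality for arrangements. What we add is the version relative to a subset $A$ and to all layers at once, which can be iterated thanks to Lemma~\ref{Lem: monotone}.
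\end{remark}

\section{A short proof of the rank conjecture}
\label{Sec: proof}

We now establish the reduction \eqref{Eq: reduction}. Following Saxena and Seshadhri \cite{SS2}, we look for a \defn{nucleus}: a small subspace $U$ such that the factors in $U$ satisfy an identity by themselves, while the other factors of the $T_i$ match up modulo $U$. The nucleus of \cite{SS2} has dimension $O(k^2)$. We build one of dimension at most $2(k-2)$, one step of a flag at a time. The steps are found by following a curve to its boundary, as one does in tropical geometry.

Until \S\ref{Sec: main proof} the field $\FF$ is algebraically closed, of any characteristic. For a product $R$ of linear forms in a space $Q$, and a subspace $Q'\subset Q$, we write $\gr_{Q'}R$ for its degeneration along the flag $0\subset Q'\subset Q$.

\begin{lemma}\label{Lem: shrink}
Let $\sum_{i=1}^kC_iR_i=0$ be a minimal relation, where the $R_i$ are products of linear forms in $Q$ and the $C_i$ are polynomials in other variables. Assume that the factors of the $R_i$ span $Q$ and that
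\[
\dim Q>\dim\langle R_1,\ldots,R_k\rangle.
\]
Then there is a subspace $0\neq Q'\subsetneq Q$, spanned by some of these factors, such that no nonempty proper subsum of $\sum_iC_i\gr_{Q'}R_i$ vanishes.
\end{lemma}

\begin{proof}
By minimality, the $R_i$ have the same degree. Choose $p\in Q^*$ and values $y$ of the other variables so that no nonempty proper subsum of $\sum_iC_i(y)R_i(p)$ vanishes. In particular, no factor vanishes at $p$.

The polynomials $R_1(p)R_i-R_i(p)R_1$ vanish at $p$, so they span a proper subspace of $\langle R_1,\ldots,R_k\rangle$. This subspace has dimension at most $\dim Q-2$. Its zero locus in $\mathbb P(Q^*)$ therefore contains an irreducible projective curve through $p$. The curve meets the hyperplane of any given factor. Let $z\in Q^*\setminus\{0\}$ represent such an intersection point, and let $z(\tau)\in Q^*\otimes\FF[[\tau]]$ parametrize a branch of the curve, with $z(0)=z$. No factor vanishes identically on the curve, so there is a nonzero power series $\phi$ with
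\begin{equation}\label{Eq: curve}
R_i\big(z(\tau)\big)=\phi(\tau)\,R_i(p)\qquad\text{for all }i.
\end{equation}

Let $Q'$ be the span of the factors that vanish at $z$. It is nonzero by the choice of $z$, and it is proper because $z\neq0$. Write $R_i=R_i'R_i''$, where $R_i'$ collects the factors in $Q'$. Then $\gr_{Q'}R_i$ is the tensor product of $R_i'$ with the image of $R_i''$ in $\Sym(Q/Q')$. We may evaluate the first of these at $z(\tau)$. We may evaluate the second at $z$, which is a linear function on $Q/Q'$. Since $R_i''(z)\neq0$, equation \eqref{Eq: curve} shows that the result is
\[
R_i'\big(z(\tau)\big)\,R_i''(z)=\phi(\tau)\,R_i(p)\big(1+O(\tau)\big).
\]
So a relation $\sum_{i\in I}C_i\gr_{Q'}R_i=0$ implies $\sum_{i\in I}C_i(y)R_i(p)=0$, and then $I$ is empty or everything.
\end{proof}

\begin{proposition}[A small nucleus]\label{Prop: nucleus}
Let $T_1+\cdots+T_k=0$ be a simple, minimal identity of degree $d$ among products of linear forms in $V$. There is a subspace $U\subseteq V$, spanned by factors of the $T_i$, with the following properties. Here $S$ denotes the set of points of $\mathbb P(V/U)$ given by the factors outside $U$.
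\begin{enumerate}
\item[i)] $\dim U\leq2(k-2)$.
\item[ii)] $|S|\leq d$ and $\el(S)\leq k-2$.
\end{enumerate}
\end{proposition}

\begin{proof}
We construct an admissible flag $0=U_0\subset\cdots\subset U_s$, starting from the trivial one. Let $T_{i,j}$ denote the tensor factor of $\gr T_i$ in $\Sym(U_j/U_{j-1})$, and put $d_j=\dim\langle T_{1,j},\ldots,T_{k,j}\rangle$. We will arrange that
\begin{equation}\label{Eq: steps}
d_j\geq2\qquad\text{and}\qquad\dim(U_j/U_{j-1})\leq d_j\qquad\text{for all }j\leq s.
\end{equation}

\emph{Extending the flag.} Suppose that the tails of the $T_i$ in $\Sym(V/U_s)$ are not all proportional. Divide them by their greatest common divisor, and call the quotients $\widetilde T_i$. A factor common to all terms has no influence on the admissibility of a refinement. Consider the nonzero subspaces $Q=U_{s+1}/U_s$ that are spanned by factors of the $\widetilde T_i$ and for which the extended flag is admissible. The span of all these factors is one of them. Choose $Q$ of minimal dimension.

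Let $R_i$ be the product of the factors of $\widetilde T_i$ that lie in $Q$. It differs from $T_{i,s+1}$ by a scalar and by a factor that does not depend on $i$, so the $R_i$ span a space of dimension $d_{s+1}$. They have no common factor and are not all constant, which gives $d_{s+1}\geq2$.

Suppose that $\dim Q>d_{s+1}$. After the common factor is removed, the minimal relation $\sum\gr T_i=0$ of the extended flag has the form $\sum C_iR_i=0$, where $C_i$ does not involve the variables of $Q$. Lemma~\ref{Lem: shrink} provides a smaller subspace $Q'$, spanned by factors, that can be inserted while keeping the flag admissible. By Lemma~\ref{Lem: flags} we may then omit $Q$. This contradicts the choice of $Q$, so \eqref{Eq: steps} holds for $j=s+1$.

\emph{The dimension of the nucleus.} The construction ends with an admissible flag for which all tails are proportional. Put $U=U_s$. Applying Lemma~\ref{Lem: Kneser} to the minimal relation $\sum\gr T_i=0$, and using \eqref{Eq: steps}, we find
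\[
\dim U\leq\sum_{j=1}^sd_j\leq2\sum_{j=1}^s(d_j-1)\leq2(k-2).
\]

\emph{The factors outside the nucleus.} Choose a linear form $\ell_p\in V$ representing each point $p\in S$. We can write
\[
T_i=N_i\prod_{p\in S}F_{i,p},
\]
where $N_i\in\Sym(U)$ and $F_{i,p}$ is a product of forms $\ell_p+u$ with $u\in U$. Since the tails are proportional, the degree $n_p\geq1$ of $F_{i,p}$ does not depend on $i$. In particular $|S|\leq d$, and the $N_i$ have the same degree. By Lemma~\ref{Lem: flags} the flag $0\subset U$ is admissible, and this says that
\begin{equation}\label{Eq: nucleus identity}
N_1+\cdots+N_k=0\quad\text{is a minimal relation.}
\end{equation}

Let $p_1,\ldots,p_m$ be the points of an elementary flat of $S$, and put $U'=U+\langle\ell_{p_1},\ldots,\ell_{p_m}\rangle$. The factors of $T_i$ in $U'$ are exactly those of $N_iF_{i,p_1}\cdots F_{i,p_m}$, and this product has a degree that does not depend on $i$. The other factors have the same nonzero product modulo $U'$ for all $i$. Taking the part of lowest degree in the variables of $U'$ in $\sum T_i=0$, we obtain
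\begin{equation}\label{Eq: subidentity}
\sum_{i=1}^kN_i\,F_{i,p_1}\cdots F_{i,p_m}=0.
\end{equation}

The forms $\ell_{p_1},\ldots,\ell_{p_m}$ are independent modulo $U$. We keep them as variables and specialize the variables of $U$ to a point $y\in U^*$. We choose $y$ so that no nonempty proper subsum of $\sum N_i(y)$ vanishes, which is possible by \eqref{Eq: nucleus identity}, and so that the finitely many forms $u$ occurring in the $F_{i,p}$ take distinct values. Each $F_{i,p_c}$ becomes a monic polynomial of degree $n_{p_c}$ in the single variable $\ell_{p_c}$. Thus \eqref{Eq: subidentity} becomes a relation in separated variables. It is minimal, as one sees from its top coefficients $N_i(y)$.

Finally, for a fixed $c$ the polynomials $F_{1,p_c},\ldots,F_{k,p_c}$ are not all equal, because the identity is simple. By the choice of $y$, the same is true after specialization. Being monic, they then span a space of dimension at least two. Lemma~\ref{Lem: Kneser} gives $m\leq k-2$.
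\end{proof}

\subsection{The main proof}\label{Sec: main proof}

\begin{proof}[Proof of Theorem~\ref{Thm: main}]
Apply Prop.~\ref{Prop: nucleus} over the algebraic closure of $\FF$. The subspace $U$ is spanned by factors, so both $U$ and $S$ are defined over $\FF$. The rank of the identity equals $\dim U+\rk(S)$, and this proves \eqref{Eq: reduction}.

If $\FF$ has characteristic zero, the coefficients of the factors generate a subfield that embeds in $\CC$. We may therefore regard $S$ as a complex configuration. Either $S$ is empty, or Theorem~\ref{Thm: elementary} gives $\rk(S)<5(k-2)$. In both cases the rank of the identity is less than $7(k-2)$.

If $\FF=\RR$, Theorem~\ref{Thm: Hansen} gives $\rk(S)\leq2(k-2)$, so the rank is at most $4(k-2)$. Example~\ref{Ex: gluing} shows that this value is attained.
\end{proof}

\begin{remark}
The reduction in \cite{SS2} bounds the rank by $O(k^2)$ plus $k$ times a Sylvester--Gallai rank. Thus even the optimal Sylvester--Gallai theorem leads there to a quadratic bound. Prop.~\ref{Prop: nucleus} removes both losses. Over $\CC$ it would still give only an exponential bound without Theorem~\ref{Thm: elementary}.
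\end{remark}

\subsection{The case of positive characteristic}

Prop.~\ref{Prop: nucleus} makes no assumption on the characteristic, so it also applies where the conjecture is false. Saxena and Seshadhri \cite{SS2} prove the following over any field: for $m,d\geq2$, a set of at most $d$ points with no elementary flat of rank $m$ has rank at most $9m\log_2d$. Taking $m=k-1$, we conclude that every simple, minimal identity with $k\geq3$ terms of degree $d\geq2$ has rank at most
\[
2(k-2)+9(k-1)\log_2d.
\]
This improves their bound $O(k^2\log d)$ to $O(k\log d)$. No smaller order of growth is valid over all fields, since there are identities of rank $\Omega(k\log d)$ in characteristic two \cite{KSx,SS1}.

\section{The optimal constants over the complex numbers}
\label{Sec: constants}

Our results determine the order of growth over $\CC$, but not the constants. By Example~\ref{Ex: gluing} and Theorem~\ref{Thm: main}, the largest rank of a complex identity with $k$ terms lies between $4(k-2)$ and $7(k-2)-1$. We do not know whether it ever exceeds the real maximum. For $k=3$ one can replace Theorem~\ref{Thm: elementary} by Kelly's theorem \cite{Kel}, which says that $\el(S)=1$ forces $\rk(S)\leq3$. Prop.~\ref{Prop: nucleus} then gives rank at most $5$, in agreement with the bound of Pereira and Yuzvinsky \cite{PY}.

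Likewise, the constant $5$ in Theorem~\ref{Thm: elementary} cannot be replaced by anything smaller than $3$. Indeed, the nine inflection points of a smooth plane cubic span no ordinary line, so $m$ copies of them in independent planes have rank $3m$ and $\el(S)=m$. Lemma~\ref{Lem: key} is sharp, but our recursion is probably wasteful, because it continues to count separately the members that have become parallel. We have not managed to exploit this. If the constant $3$ were correct, Prop.~\ref{Prop: nucleus} would lower the bound in Theorem~\ref{Thm: main}:~(i) to $5(k-2)$.

\end{document}
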